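\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Hc}{{\mathcal H}}
\newcommand{\Lc}{{\mathcal L}}
\newcommand{\Bc}{{\mathcal B}}
\newcommand{\pO}{\partial\Omega}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}


\begin{document}

\title[Poincar\'e operator in a shell]{The absolutely continuous spectrum of the Poincar\'e operator in a rotating spherical shell}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Poincar\'e operator, which governs small oscillations of an ideal fluid in a rotating container. In a ball its eigenfunctions, the inertial modes, form a complete system. We prove that in a spherical shell they never do: for every ratio of the radii and every azimuthal wave number, the absolutely continuous spectrum is the whole interval $[-1,1]$. For an arbitrary container of revolution we reduce the problem to a zero order system on the wall, and find from its principal symbol that each frequency having a wave attractor belongs to the absolutely continuous spectrum. We then show that in the shell such frequencies form an open dense set.
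\end{abstract}
\maketitle

\section{Introduction}
In the paper \cite{MR}, Y.~Miyanishi and G.~Rozenblum study the Neumann--Poincar\'e operator in three-dimensional elasticity. Building on \cite{AAL}, they treat it as a zero order matrix pseudodifferential operator on the boundary. The principal symbol is found by freezing the coefficients at a point, all other terms are weaker, and the essential spectrum arises where the symbol fails to be invertible. We consider another zero order operator bearing Poincar\'e's name, the one describing small oscillations of an ideal fluid in a rotating container.

The eigenfunctions of this operator are called inertial modes. Whether they form a complete system is a basic question of the theory, going back to Greenspan's book \cite{Gr}. The spectrum is always the interval $[-1,1]$, see \cite{Ra}, and the modes are complete in a ball \cite{IJW} and in any ellipsoid \cite{BR}, \cite{CV}. For the spherical shell, a negative answer has been expected since Stewartson and Rickard \cite{SR} met singularities in the modes of a thin shell. Rieutord, Georgeot and Valdettaro \cite{RGV} related these singularities to \emph{wave attractors}, the stable closed rays studied earlier in \cite{Br}, \cite{ML}. Their computations indicate that most frequencies have an attractor, and they argue that an attractor is incompatible with square integrability. As far as we know, neither the incompleteness of the modes in the shell nor the density of the frequencies with attractors has been proved.

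Rigorous results on the continuous spectrum concern other geometries. For the two-dimensional problem and for some special containers see \cite{Ra}, \cite{Tr} and the literature cited there. Colin de Verdi\`ere and Saint-Raymond \cite{CS}, and then Dyatlov and Zworski \cite{DZ}, developed the theory of attractors for zero order operators on closed surfaces. The closest work is that of Dyatlov, Wang and Zworski \cite{DWZ}. They describe the spectrum near a given frequency for a simply connected planar domain, assuming that the ray dynamics is of Morse--Smale type and that each family of characteristics touches the boundary at two points only. These results do not cover the shell. There the rays graze the inner wall, so the ray map is discontinuous; they also cross the axis, and the Morse--Smale property is not known.

We prove that in every spherical shell, and for every azimuthal wave number, the absolutely continuous spectrum equals $[-1,1]$ (Theorem \ref{Main}). In particular, the inertial modes are incomplete. This follows from two results. The first one (Theorem \ref{ThAC}) holds for any smooth container of revolution: a single attractor produces absolutely continuous spectrum, whatever the other rays do. The second one (Theorem \ref{ThDense}) says that in the shell the frequencies having an attractor are dense.

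A symbol computation resembling that of \cite{MR} enters in the first result. We represent the pressure by potentials and compute the principal symbol of the resulting system on the wall with frozen coefficients. This symbol degenerates at exactly one of the orders of singularity that we use, and the curvature and the azimuthal wave number contribute only weaker terms. Singular solutions of the type so obtained are familiar from \cite{Og}, \cite{CS}, \cite{DZ}, \cite{DWZ}. To pass from them to the spectrum we use Cook's method \cite[Sect.~XI.3]{RS}. In the second result we close rays by rotating their direction, in the spirit of Peixoto \cite{Pe}, and make the closed ray stable by steering it to the critical latitude of the inner wall.

In Sect.~2 we recall the equations and define attractors. Sect.~3 contains the construction of the potentials and its spectral consequences. Sect.~4 is devoted to the rays in the shell. In the last section we discuss other containers and the questions which remain open.

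The shell is the standard model of a liquid planetary core, and attractors play a part in the theory of tidal dissipation \cite{Og}. In these terms, our results give free motions of finite energy, with frequencies in any prescribed band, whose energy gathers in an arbitrarily thin layer.

\section{The Poincar\'e equation and the Poincar\'e operator}
\subsection{The operator and its symbol}
Let $\Omega\subset\R^3$ be a bounded domain with smooth boundary and outward unit normal $\nu$, invariant under the rotations about the $x_3$-axis. We use cylindrical co-ordinates $(r,\phi,z)$. If the container rotates with angular velocity $\frac12$, small motions of the fluid satisfy
\begin{equation*}
 \partial_t u+e_3\times u+\nabla p=0,\quad \dv u=0 \ \text{ in }\Omega,\qquad u\cdot\nu=0\ \text{ on }\pO .
\end{equation*}
Let $\Hc$ be the closure in $L^2(\Omega;\mathbb C^3)$ of the smooth compactly supported solenoidal fields. Its orthogonal complement is $\nabla H^1(\Omega)$. Denote by $\Pi$ the orthogonal projection onto $\Hc$ and by $C$ the Hermitian matrix $Cu=-ie_3\times u$. The \emph{Poincar\'e operator} is
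\begin{equation*}
 P=\Pi C:\Hc\to\Hc .
\end{equation*}
It is self-adjoint, $\|P\|\le1$, and the motion is given by $u(t)=e^{-itP}u(0)$.

For $m\in\Z$, let $\Hc_m$ consist of the fields in $\Hc$ whose cylindrical components are proportional to $e^{im\phi}$. These subspaces reduce $P$, and we denote the corresponding parts by $P_m$. Complex conjugation transforms $P_m$ into $-P_{-m}$, so it suffices to study positive frequencies.

Inside $\Omega$, $P$ is a zero order pseudodifferential operator with principal symbol $(E-\Lambda(\xi))C(E-\Lambda(\xi))$. Here $E$ is the unit matrix and $\Lambda(\xi)=|\xi|^{-2}\xi\xi^\top$ is the projection which also enters the Lam\'e symbol in \cite{MR}. The eigenvalues of this symbol are $0,\pm\xi_3/|\xi|$, which accounts for the essential spectrum $[-1,1]$. The interior symbol is the same for the ball and for the shell, so the type of the spectrum has to be decided at the wall.

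\subsection{The equation for the pressure}
Let $0<\omega<1$ and $\kappa=\kappa(\omega)=\omega^{-1}\sqrt{1-\omega^2}$; note that $\kappa'<0$. To a function $q$ proportional to $e^{im\phi}$ we associate the field
\begin{equation}\label{uq}
 u=(C-\omega)^{-1}\nabla q=\frac{\omega\nabla' q-ie_3\times\nabla q}{1-\omega^2}-\frac{\partial_zq}{\omega}\,e_3,
\end{equation}
where the prime refers to the variables $x_1,x_2$. Then $\dv u=\frac{\omega}{1-\omega^2}\Lc q$ and $u\cdot\nu=\frac{\omega}{1-\omega^2}\Bc q$, with
\begin{equation}\label{LB}
 \Lc=\Delta'-\kappa^2\partial_z^2,\qquad
 \Bc=\nu_r\partial_r-\kappa^2\nu_z\partial_z-\frac{m\nu_r}{\omega r}.
\end{equation}
The equation $\Lc q=0$ is the Poincar\'e equation. Its characteristic surfaces of revolution are the double cones $\kappa r=|z-z_0|$. The upper and the lower nappes of such a cone are given by $\zeta^+=z_0$ and $\zeta^-=z_0$, where $\zeta^\pm=z\mp\kappa r$.

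We draw all sets in the meridian half-plane $r\ge0$. Let $\tau=(-\nu_z,\nu_r)$ be the unit tangent to the wall and $\Bc^0$ the principal part of $\Bc$. The vector $(\pm1,\kappa)$ points upwards along the nappe $\zeta^\pm=z_0$. Since $\partial_\tau\zeta^\pm=\nu_r\pm\kappa\nu_z$, we have
\begin{equation}\label{frozen}
 \Bc^0\zeta^\pm=\mp\kappa\,\partial_\tau\zeta^\pm,\qquad (\pm1,\kappa)\cdot\nu=\pm\,\partial_\tau\zeta^\pm .
\end{equation}

\subsection{Rays and attractors}
Consider a connected component of the intersection of a characteristic cone with $\overline\Omega$. We call it a \emph{leg} if it is an arc lying in $\Omega$ except for its two ends, the ends are off the axis, and $\partial_\tau\zeta^+\ne0$, $\partial_\tau\zeta^-\ne0$ at both ends. Thus a leg is a segment, or two segments meeting at the vertex of the cone, and $z$ is strictly monotone along it. Exactly two segments of characteristics go from an end of a leg into $\Omega$, one of each type $\pm$.

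A \emph{closed ray} is a cyclic sequence of distinct oriented legs $L_1,\dots,L_N$ such that $L_{j+1}$ starts at the end $x^j$ of $L_j$. Let $z_j$ be the height of the vertex of the cone containing $L_j$. Set $\delta_j=1$ if $z$ increases along $L_j$, and $\delta_j=-1$ otherwise. Near each nappe met by $L_j$ we put
\begin{equation*}
 \Phi_j=\delta_j(\zeta^\pm-z_j),
\end{equation*}
with the sign of that nappe. By \eqref{frozen}, the scalar product of $\nu$ with the direction $\delta_j(\pm1,\kappa)$ of the leg equals $\pm\partial_\tau\Phi_j$. At a reflection this product changes its sign, and the type of the nappe changes too. Therefore
\begin{equation*}
 \mu_j=\frac{\partial_\tau\Phi_{j+1}(x^j)}{\partial_\tau\Phi_j(x^j)}>0 .
\end{equation*}
A neighboring ray running along $\Phi_j=h$ continues along $\Phi_{j+1}=\mu_jh+O(h^2)$. So $\mu=\mu_1\cdots\mu_N$ is the derivative of the return map.

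\begin{definition}
A closed ray is an \emph{attractor} if $\mu<1$.
\end{definition}

\begin{lemma}\label{LemSpeed}
An attractor existing at a frequency $\omega_0$ persists for $\omega$ near $\omega_0$ and depends smoothly on $\omega$. The derivative $w_j=\partial_\omega\Phi_j$, taken at fixed $x$, is positive everywhere on $L_j$.
\end{lemma}
\begin{proof}
The first statement follows from the implicit function theorem, since $\mu\neq1$. On $L_j$ we have $\pm\kappa r=z-z_j$, whence
\begin{equation*}
 w_j=\frac{|\kappa'|}{\kappa}\,\delta_j(z-z_j)-\delta_j z_j'(\omega).
\end{equation*}
This function increases strictly along $L_j$. Both $\Phi_j$ and $\Phi_{j+1}$ vanish at the wall point $x^j(\omega)$; differentiating in $\omega$, we get $w_{j+1}(x^j)=\mu_jw_j(x^j)$. Start from any point of the ray, with the value $w$, and go once around. This gives $w>\mu w$, so $w>0$.
\end{proof}

\section{Potentials generated by an attractor}
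In this section we fix $m\in\Z$ and an attractor at a frequency $\omega_0\in(0,1)$. The frequency $\omega$ ranges over a small open interval $I\ni\omega_0$, and smoothness always means joint smoothness in the space variables and $\omega$.

\subsection{Conical potentials}
Let $\theta(k)$ be a smooth function equal to $0$ for $k\le1$ and to $1$ for $k\ge2$. For a non-real $s=s(\omega)$ with $\operatorname{Re}s\ge1$ we set
\begin{align}
 Q_j^s&=e^{im\phi}\int_0^\infty J_m(k\kappa r)\,e^{i\delta_jk(z-z_j)}k^{\frac12-s}\theta(k)\,dk\label{Bessel}\\
 &=\frac{(i\delta_j)^{-m}}{2\pi}\int_0^\infty\!\!\int_0^{2\pi}e^{ik\Psi_j}e^{im\vartheta}k^{\frac12-s}\theta(k)\,d\vartheta\,dk,\label{plane}
\end{align}
where $J_m$ is the Bessel function and
\begin{equation*}
 \Psi_j=\delta_j\big(z-z_j+\kappa(x_1\cos\vartheta+x_2\sin\vartheta)\big).
\end{equation*}
These integrals, their derivatives and their traces on the wall are understood as oscillatory integrals. Each plane wave in \eqref{plane} solves the Poincar\'e equation, so $\Lc Q_j^s=0$ in all of $\R^3$, the axis included.

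The equations $\Psi_j=\partial_\vartheta\Psi_j=0$ have a solution $\vartheta$ only if $x$ lies on the cone with vertex $z_j$. Hence $Q_j^s$ is smooth off this cone. For $x\in L_j$, at every such solution,
\begin{equation}\label{speed}
 \partial_\omega\Psi_j=w_j(x)>0 .
\end{equation}

To describe the singularity, we use the distributions
\begin{equation*}
 h_s(t)=\Gamma(1-s)(0-it)^{s-1},\qquad s\notin\Z .
\end{equation*}
The difference between $h_s(t)$ and $\int_0^\infty e^{ikt}k^{-s}\theta(k)\,dk$ is smooth in $(t,s)$, and
\begin{equation}\label{hs}
 h_s'=ih_{s-1},\qquad th_s(t)=-is\,h_{s+1}(t),\qquad h_s(at)=a^{s-1}h_s(t),\quad a>0 .
\end{equation}
We substitute into \eqref{Bessel} the Hankel expansion \cite[\S7.21]{Wa},
\begin{equation*}
 J_m(y)\sim(2\pi y)^{-\frac12}\sum_\pm e^{\pm i(y-\pi(2m+1)/4)}\big(1+d_1^\pm y^{-1}+\dots\big),
\end{equation*}
which may be differentiated term by term. Near a point of $L_j$ off the axis only one of the two exponentials gives a singularity, and
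\begin{equation}\label{expansion}
 e^{-im\phi}Q_j^s=\frac{\epsilon}{\sqrt{2\pi\kappa r}}\Big(h_s(\Phi_j)+\sum_{l=1}^{5}b_l\,h_{s+l}(\Phi_j)\Big)\mod C^4 .
\end{equation}
Here the $b_l$ are smooth, and $\epsilon=e^{\pm i\delta_j\pi(2m+1)/4}$, with the sign of the nappe. Thus the passage through the axis changes only a constant phase in the leading term.

\subsection{The boundary symbol}
Let $\gamma=\gamma(\omega)$ be a smooth real function without zeros, to be chosen below. On the wall near $x^j$ we take as a co-ordinate the arc length $\sigma$ counted from $x^j(\omega)$, oriented so that $a_j=\partial_\sigma\Phi_j(x^j)>0$. Then $\partial_\sigma\Phi_{j+1}(x^j)=\mu_ja_j$, and each of $\Phi_j,\Phi_{j+1}$ is the product of $\sigma$ and a smooth positive function.

We apply $\Bc$ to \eqref{expansion} with $s=1+n+i\gamma$, $n=0,\dots,4$. By \eqref{frozen}, $\Bc^0$ acts on functions of $\Phi_j$ as $\mp\kappa\partial_\tau$. Next we expand all smooth factors by the Taylor formula at $\sigma=0$ and use \eqref{hs}. The functions $h_{l+i\gamma}(\sigma)$ with $l\ge5$ belong to $C^3$. So we obtain, modulo $C^3$,
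\begin{equation}\label{trace}
\begin{split}
 e^{-im\phi}\Bc Q_j^{1+n+i\gamma}&=A_j\epsilon_j\,a_j^{\,n+i\gamma}h_{n+i\gamma}(\sigma)+\sum_{n<l\le4}B_{j,n,l}\,h_{l+i\gamma}(\sigma),\\
 e^{-im\phi}\Bc Q_{j+1}^{1+n+i\gamma}&=A_j\tilde\epsilon_j\,(\mu_ja_j)^{n+i\gamma}h_{n+i\gamma}(\sigma)+\sum_{n<l\le4}\tilde B_{j,n,l}\,h_{l+i\gamma}(\sigma).
\end{split}
\end{equation}
Here $A_j=(\kappa/2\pi r(x^j))^{1/2}$, the numbers $\epsilon_j,\tilde\epsilon_j$ have modulus one and do not depend on $\omega$ or $n$, and $B_{j,n,l},\tilde B_{j,n,l}$ are smooth functions of $\omega$. The leading terms are those of the problem with coefficients frozen at $x^j$. The curvature of the wall and the last term of $\Bc$ in \eqref{LB} enter only the sums.

Choose smooth rotation invariant functions $\varrho_j$ on $\R^3$, equal to $1$ near $L_j$ and to $0$ near the rest of the intersection of the $j$-th cone with $\overline\Omega$. If $I$ is small, the same functions serve for all $\omega\in I$. We look for the pressure in the form
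\begin{equation}\label{ansatz}
 q_\omega=\sum_{j=1}^N\varrho_j\sum_{n=0}^4c_{j,n}(\omega)\,Q_j^{1+n+i\gamma}.
\end{equation}
The function $\Lc q_\omega$ is smooth on $\overline\Omega\times I$, since the derivatives of $\varrho_j$ vanish near the singularities of $Q_j^s$ in $\overline\Omega$. On the wall, $\Bc q_\omega$ can be singular only at the points $x^j$, and only the legs $L_j,L_{j+1}$ pass through $x^j$. By \eqref{trace}, the coefficient of $h_{n+i\gamma}$ vanishes at all these points if
\begin{equation}\label{system}
 c_{j+1,n}-\upsilon_j\,\mu_j^{-n-i\gamma}c_{j,n}=d_{j,n},\qquad j\in\Z/N\Z .
\end{equation}
Here $\upsilon_j=-\epsilon_j/\tilde\epsilon_j$, and $d_{j,n}$ is a linear combination, with smooth coefficients, of the $c_{j',n'}$ with $n'<n$. In particular, $d_{j,0}=0$.

The matrix of \eqref{system} is the principal symbol of our boundary system, evaluated on the singularities of order $n+i\gamma$. Up to a sign, its determinant is $1-\upsilon_1\cdots\upsilon_N\,\mu^{-n-i\gamma}$. We write $\upsilon_1\cdots\upsilon_N=e^{i\gamma_0}$ with $0<\gamma_0\le2\pi$, and choose
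\begin{equation*}
 \gamma(\omega)=\frac{\gamma_0}{\log\mu(\omega)}\ne0 .
\end{equation*}
Then the determinant becomes $1-\mu^{-n}$. For $n=0$ it vanishes, and \eqref{system} has a smooth solution with $c_{1,0}=1$. For $n=1,\dots,4$ it does not vanish, and the remaining coefficients are found one order after another.

Finally, consider a point of $L_1$ lying off the axis and off the other legs. Near this point, \eqref{expansion} gives $|\nabla q_\omega|\ge c|\Phi_1|^{-1}$ with $c>0$, so $\nabla q_\omega\notin L^2$. We have arrived at the following statement.

\begin{proposition}\label{PropQuasi}
The coefficients in \eqref{ansatz} can be chosen so that the field $u_\omega=(C-\omega)^{-1}\nabla q_\omega$ satisfies
\begin{equation*}
 \dv u_\omega\in C^\infty(\overline\Omega\times I),\qquad u_\omega\cdot\nu\in C^3(\pO\times I),
\end{equation*}
while $u_\omega\notin L^2(\Omega)$ for each $\omega\in I$.
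\end{proposition}

\subsection{The absolutely continuous spectrum}
\begin{theorem}\label{ThAC}
Let $\Omega$ be a bounded domain of revolution with smooth boundary, having an attractor at a frequency $\omega_0\in(0,1)$. Then, for every $m\in\Z$, the absolutely continuous spectrum of $P_m$ contains neighborhoods of $\omega_0$ and $-\omega_0$.

Moreover, let $\mathcal N$ be any neighborhood in $\R^3$ of the surface obtained by rotating the attractor. Then there is a nonzero vector $u_*$ in the absolutely continuous subspace of $P_m$, with spectral support arbitrarily close to $\omega_0$, such that
\begin{equation}\label{concentration}
 \|e^{-itP}u_*\|_{L^2(\Omega\setminus\mathcal N)}=O(t^{-2}),\qquad t\to+\infty .
\end{equation}
\end{theorem}

\begin{proof}
Take a function $F\in C_0^\infty(I)$, not identically zero, and set
\begin{equation*}
 V(t)=\int e^{-i\omega t}F(\omega)u_\omega\,d\omega,\qquad p(t)=\int e^{-i\omega t}F(\omega)q_\omega\,d\omega .
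\end{equation*}
By \eqref{plane}, these are sums of oscillatory integrals in $(k,\vartheta,\omega)$ with the phases $k\Psi_j-t\omega$. We split each of them into two parts by a cut-off in $(x,\vartheta,\omega)$.

Away from the set $\Psi_j=\partial_\vartheta\Psi_j=0$ we integrate by parts in $k$ and $\vartheta$. This part is the Fourier transform in $\omega$ of a smooth compactly supported function, so it is smooth and decays rapidly as $|t|\to\infty$. Near this set we have $\partial_\omega\Psi_j\ge c>0$ by \eqref{speed}, and we integrate by parts in $\omega$. For bounded $t$ and large $k$ each step gains a factor $O(k^{-1}\log k)$. For $t\le0$ each step gains $O((k+|t|)^{-1}\log(1+k))$.

Consequently $V$ and $p$ are smooth on $\R\times\overline\Omega$, and $\|V(t)\|$ decays rapidly as $t\to-\infty$. As $t\to+\infty$, $V(t)$ decays rapidly outside any neighborhood of the attractors with frequencies in $\supp F$.

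Put $U(t)=\Pi V(t)\in\Hc_m$. Then $V-U=\nabla h$, where $h$ has zero mean value. Green's formula, the Poincar\'e inequality and the trace theorem give
\begin{equation*}
 \|V-U\|\le c\big(\|\dv V\|_{L^2(\Omega)}+\|V\cdot\nu\|_{L^2(\pO)}\big)=O\big((1+|t|)^{-3}\big).
\end{equation*}
The last estimate follows from Proposition \ref{PropQuasi} by three integrations by parts in $\omega$. By \eqref{uq}, $CV-i\partial_tV=\nabla p$. Applying $\Pi$, we find that
\begin{equation*}
 i\partial_tU-PU=\Pi C(V-U)=O\big((1+|t|)^{-3}\big).
\end{equation*}
The derivative of $e^{itP}U(t)$ is therefore integrable. So $U$ is bounded, the limit $u_*=\lim_{t\to+\infty}e^{itP}U(t)\in\Hc_m$ exists, and
\begin{equation}\label{Cook}
 \|e^{-itP}u_*-V(t)\|=O(t^{-2}),\qquad t\to+\infty .
\end{equation}
It remains to check three properties of $u_*$.

First, $u_*\ne0$. Otherwise $\|V(t)\|$ would be integrable over $\R$, and the Fourier inversion formula would give $F(\omega)u_\omega\in L^2(\Omega)$ for all $\omega$. This contradicts Proposition \ref{PropQuasi}.

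Second, the spectral support of $u_*$ lies in $\supp F$. Indeed, let $\varphi(\omega)=\int\check\varphi(s)e^{-is\omega}ds$ be a function in $C_0^\infty(\R)$ vanishing on $\supp F$. Then $\int\check\varphi(s)U(t+s)\,ds=0$ for all $t$. By dominated convergence,
\begin{equation*}
 \varphi(P)u_*=\lim_{t\to+\infty}e^{itP}\int\check\varphi(s)U(t+s)\,ds=0 .
\end{equation*}

Third, $u_*$ lies in the absolutely continuous subspace. Let $f$ be a smooth compactly supported solenoidal field. Since $\nabla_x\Psi_j\ne0$, the function $\omega\mapsto(u_\omega,f)$ is smooth, so $(V(t),f)$ decays rapidly. By \eqref{Cook}, the sequence $(e^{-inP}u_*,f)$, $n\ge0$, is square summable. These numbers are the Fourier coefficients of the spectral measure of the pair $u_*,f$, regarded as a measure on $(-\pi,\pi)$. After subtracting an $L^2$ density, we obtain a measure whose Fourier coefficients vanish for $n\ge0$. Such a measure is absolutely continuous by the theorem of F.~and M.~Riesz \cite[Theorem 17.13]{Ru}. Hence the singular component of $u_*$ is orthogonal to all such $f$, and it equals zero.

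We see that the absolutely continuous spectrum of $P_m$ meets $\supp F$ for each $F$. Being closed, it contains $I$. Applying this to $P_{-m}$, we find that it contains $-I$ as well. If $\supp F$ is sufficiently close to $\omega_0$, then \eqref{Cook} implies \eqref{concentration}.
\end{proof}

\section{Density of attractors in the spherical shell}
\subsection{The ray map}
Let now $\Omega=\{\eta<|x|<1\}$, $0<\eta<1$. We write $\omega=\sin\frac\alpha2$, $0<\alpha<\pi$, and describe the rays by a map on the wall, as is done in \cite{RGV}.

It is convenient to allow negative $r$. The rays then unfold into broken lines in an annulus, with edges lying alternately on the level lines of
\begin{equation*}
 \ell_\pm=r\cos\tfrac\alpha2\pm z\sin\tfrac\alpha2 .
\end{equation*}
Let $\rho(\cos\vartheta,\sin\vartheta)$, $\rho\in\{\eta,1\}$, be an end of an edge of the family $\pm$. We assign to this end the \emph{angle} $t=\pm\vartheta-\frac\alpha2$, so that $\ell_\pm=\rho\cos t$. The angles obey three rules. A reflection replaces $t$ by $-t-\alpha$. An edge with both ends on the outer circle has opposite angles at its ends. An edge with the angle $\chi$ on the inner circle has the angle $g(\chi)$ on the outer one, where
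\begin{equation*}
 g(\chi)=\arccos(\eta\cos\chi)\quad\text{for }0<\chi<\pi,\qquad g(\chi+\pi)=g(\chi)+\pi .
\end{equation*}
The function $g$ is odd and maps $(0,\pi)$ onto $(\psi_0,\pi-\psi_0)$, where $\psi_0=\arccos\eta$. We have
\begin{equation}\label{gprime}
 0<g'(\chi)=\frac{\eta\sin\chi}{\sqrt{1-\eta^2\cos^2\chi}}\le\eta,\qquad 0<\chi<\pi,
\end{equation}
and $g'$ tends to zero at the ends of this interval.

All the rules make sense modulo $\pi$, so from now on the angles lie on the circle $\R/\pi\Z$. Suppose that the ray leaves the outer wall with the angle $y-\alpha$. Then it next leaves this wall with the angle $G_\alpha(y)-\alpha$, where
\begin{equation}\label{G}
 G_\alpha(y)=\begin{cases} y-\alpha,& |y-\alpha|<\psi_0,\\
 g(\chi+\alpha),& y-\alpha=g(\chi),\ \ 0<\chi<\pi,\ \chi\ne\pi-\alpha .\end{cases}
\end{equation}
We speak of a \emph{free step} in the first case and of a \emph{core step} in the second one. The map is undefined at three \emph{singular points}, which correspond to rays tangent to the inner wall:
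\begin{equation*}
 b=\alpha-\psi_0,\qquad a=\alpha+\psi_0,\qquad c=\alpha+g(\pi-\alpha).
\end{equation*}
With the notation $v=g(\alpha)$, the three \emph{branches} of $G_\alpha$ are increasing analytic bijections
\begin{equation}\label{branches}
 (b,a)\to(-\psi_0,\psi_0),\qquad (a,c)\to(v,\pi-\psi_0),\qquad (c,b+\pi)\to(\psi_0,v).
\end{equation}
An iterate $G_\alpha^n(y)$ is called \emph{defined} if none of the preceding iterates is singular. An \emph{attracting cycle} is a periodic orbit, of period $n$ say, on which $(G_\alpha^n)'<1$. Inequalities between angles will refer to lifts to $\R$ chosen by continuity.

We need three properties of this family of maps.

\emph{Monotonicity.} By \eqref{gprime}, the singular points increase with $\alpha$, with speed at least $1-\eta$. For a core step put $p=g'(\chi)$ and $p^*=g'(\chi+\alpha)$. Then $\partial_yG=p^*/p$ and $\partial_\alpha G=p^*(1-1/p)<0$. For a free step $\partial_\alpha G=-1$. Let $\alpha\le\alpha'$ and $y\ge y'$, and let $(y,\alpha)$, $(y',\alpha')$ belong to the same branch. Then the whole rectangle $[y',y]\times[\alpha,\alpha']$ belongs to this branch, and
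\begin{equation}\label{comparison}
 G_\alpha(y)\ge G_{\alpha'}(y').
\end{equation}

\emph{Speed.} Let $y_{n+1}(\alpha)=G_\alpha(y_n(\alpha))$ be an orbit depending smoothly on $\alpha$, and put $f_n=1-y_n'$. For a free step and for a core step we have, respectively,
\begin{equation}\label{recursion}
 f_{n+1}=1+f_n,\qquad f_{n+1}=1-p_n^*+\frac{p_n^*}{p_n}f_n .
\end{equation}
So $f_n>0$ implies $f_{n+1}\ge1-\eta$, and $f_n>\eta$ implies $f_{n+1}>1$.

\emph{Reversibility.} It follows from \eqref{G} that the involution $y\mapsto\alpha-y$ conjugates $G_\alpha$ to its inverse. It sends $a,b,c$ to $-\psi_0,\psi_0,v$, respectively.

The main part will be played by the orbit $v_n(\alpha)=G_\alpha^n(v)$. Each $v_n$ is analytic on the open set where it is defined. From now on $f_n=1-v_n'$. Since $f_0=1-g'(\alpha)$, we have $f_n\ge1-\eta$ for all $n$.

\subsection{Three sources of attracting cycles}
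The first lemma uses the strong contraction of $G_\alpha$ on both sides of $c$, that is, near the critical latitude of the inner wall.

\begin{lemma}\label{LemConn}
If $v_k(\alpha_*)$ equals $a$ or $b$ for some $k\ge0$, then attracting cycles exist for some $\alpha$ arbitrarily close to $\alpha_*$.
\end{lemma}
\begin{proof}
Let $v_k=a$. By reversibility, $G_{\alpha_*}^k(-\psi_0)=c$. The function $D(\alpha)=c(\alpha)-G_\alpha^k(-\psi_0)$ is analytic near $\alpha_*$ and vanishes at $\alpha_*$. By monotonicity, $D'>0$. For small $s>0$,
\begin{equation*}
 G_\alpha(c-s)=\arccos\big(\eta\cos(g^{-1}(g(\pi-\alpha)-s)+\alpha)\big).
\end{equation*}
The right-hand side is analytic near $s=0$ and equals $\pi-\psi_0+O(s^2)$. Hence $G_\alpha^{k+1}(c-s)=c-R(s,\alpha)$, where $R$ is analytic near $(0,\alpha_*)$ and $R=D(\alpha)+O(s^2)$. The map $R(\cdot,\alpha)$ has a fixed point $s=D+O(D^2)$, with derivative $O(D)$. For $\alpha$ slightly greater than $\alpha_*$ this $s$ is positive, so it gives an attracting cycle. If $v_k=b$, we argue in the same way with $\psi_0$, $c+s$ and $\alpha<\alpha_*$.
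\end{proof}

\begin{lemma}\label{LemSweep}
Let $y(\alpha)$ be continuous and nonincreasing on an open interval $J\subset(0,\pi)$. If $G^n_\alpha(y(\alpha))$ is nonsingular for all $n\ge0$ and all $\alpha\in J$, then $G_\alpha$ has an attracting cycle for some $\alpha\in J$.
\end{lemma}
\begin{proof}
Each function $y_n(\alpha)=G^n_\alpha(y(\alpha))$ is continuous, nonincreasing and stays in one branch. Fix $\alpha'<\alpha''$ in $J$ and put $Y_n=[y_n(\alpha''),y_n(\alpha')]$. The singular points increase with speed at least $1-\eta$. So $Y_n$ lies in that branch for all $\alpha\in[\alpha',\alpha'']$. Moreover, for $\alpha$ in the middle third $M$ of $[\alpha',\alpha'']$, the distance from $Y_n$ to the singular points has a positive lower bound independent of $n$. Therefore $\partial_\alpha G\le-c_0<0$ on all the sets $Y_n\times M$.

Let $M'$ be the middle third of $M$. By the last estimate and \eqref{comparison}, there is $d>0$ such that, for all $\alpha\in M'$ and all $n$, the set $G_\alpha(Y_n)$ lies in $Y_{n+1}$ at a distance at least $d$ from its ends. By compactness, there are $n<n'$ such that the arcs $Y_n$ and $Y_{n'}$ have corresponding ends less than $d$ apart. Then $R_\alpha=G_\alpha^{n'-n}$ maps $Y_n$ into its interior for all $\alpha\in M'$.

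Since $\partial_\alpha R<0$, Sard's theorem shows that for almost every $\alpha\in M'$ all zeros of $R_\alpha(y)-y$ on $Y_n$ are simple. This function is positive at the left end of $Y_n$ and negative at the right end. So $R_\alpha'<1$ at one of its zeros.
\end{proof}

For a thin shell, the first few $v_n$ may increase with $\alpha$. The next lemma allows us to get past them.

\begin{lemma}\label{LemFast}
Suppose that there are no attracting cycles for $\alpha$ in an open interval $J\subset(0,\pi)$. Then for some $\alpha\in J$ and some $n$ the point $v_n(\alpha)$ is defined and $f_n(\alpha)>1$.
\end{lemma}
\begin{proof}
We begin with a consequence of \eqref{recursion}. If $f_{n+1}\le\eta$, then the $n$-th step is a core step and
\begin{equation}\label{slow}
 1-\eta\le f_n<p_n\le\eta,\qquad p_n^*\ge1-f_{n+1}\ge1-\eta .
\end{equation}
The lower bounds for $p_n$ and $p_n^*$ keep $v_n$ at a distance from the singular points which depends only on $\eta$.

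Assume that the lemma is false. Suppose first that for some $\alpha\in J$ all $v_n$ are defined. Then $f_n\le\eta$ for all $n$, so \eqref{slow} always holds. By \eqref{recursion},
\begin{equation*}
 G_\alpha'(v_n)f_n\le f_{n+1}-(1-\eta)\le\eta f_{n+1}.
\end{equation*}
Hence $(G_\alpha^j)'(v_n)\le\eta^j/(1-\eta)$ for all $n$ and $j$. Fix $\eta_1\in(\eta,1)$. The function $\log G_\alpha'$ is uniformly continuous away from the singular points. So, by induction in $j$, there is $\rho>0$ such that $G_\alpha^j$ is defined on the $\rho$-neighborhood of each $v_n$ and its derivative there is at most $\eta_1^j/(1-\eta)$. We can choose $n$ and an arbitrarily large $j$ with $|v_{n+j}-v_n|<\rho/2$. Then $G_\alpha^j$ is a contraction of this neighborhood into itself. This gives an attracting cycle, contrary to the hypothesis.

Thus for each $\alpha\in J$ the orbit of $v$ reaches a singular point, and by Lemma \ref{LemConn} this point is $c$. For some $n$ the equality $v_n=c$ holds on an uncountable set. By analyticity it holds on some interval. Let $J_1\subset(0,\pi)$ be a maximal open interval on which $v_n$ is defined and equals $c$. On $J_1$ we have $f_n=1-c'\le\eta$. So \eqref{slow} holds with $n$ replaced by each of $n-1,\dots,0$, and $g'(\alpha)=1-f_0\ge1-\eta$. The last inequality shows that the ends of $J_1$ lie inside $(0,\pi)$. By \eqref{slow}, the points $v_0,\dots,v_{n-1}$ remain nonsingular at these ends. Then the identity $v_n=c$ continues analytically beyond $J_1$, which contradicts maximality.
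\end{proof}

\subsection{The spectrum of the shell}
\begin{theorem}\label{ThDense}
For every $\eta\in(0,1)$, the frequencies at which the shell has an attractor form an open dense subset of $(0,1)$.
\end{theorem}

\begin{proof}
This set is open by Lemma \ref{LemSpeed}. We show first that the values of $\alpha$ with an attracting cycle are dense. Suppose that an open interval $I_0\subset(0,\pi)$ contains no such values. By Lemma \ref{LemConn}, the orbit of $v$ does not reach $a$ or $b$ for $\alpha\in I_0$. By Lemma \ref{LemFast}, after shrinking $I_0$ we may assume that $v_{n_0}$ is defined and $f_{n_0}>1$ throughout $I_0$. Then, by \eqref{recursion},
\begin{equation}\label{fast}
 f_n(\alpha)>1\quad\text{whenever }\alpha\in I_0,\ n\ge n_0\text{ and }v_n(\alpha)\text{ is defined.}
\end{equation}
In particular, these $v_n$ decrease with $\alpha$. The plan is to let the orbit of $v$ pass close to $c$ twice, and to deduce from this that the orbit of $-\psi_0$ reaches $c$.

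\emph{Step 1. Two passages.} By Lemma \ref{LemSweep}, there is a least $n_1\ge n_0$ such that $v_{n_1}(\alpha_1)$ is singular for some $\alpha_1\in I_0$. Necessarily $v_{n_1}(\alpha_1)=c(\alpha_1)$. On a short interval $J=(\alpha_1,\alpha_2)$ the point $v_{n_1}$ lies just to the left of $c$. So $y_0=v_{n_1+1}$ is defined on $J$, and by \eqref{branches}
\begin{equation*}
 y_0(\alpha)=-\psi_0-\varepsilon(\alpha),
\end{equation*}
where $\varepsilon$ is continuous and increasing, with $\varepsilon(\alpha_1+0)=0$. We take $J$ so short that $\alpha+\varepsilon(\alpha)/(1-\eta)\in I_0$ for all $\alpha\in J$.

Put $y_j=v_{n_1+1+j}$. By Lemma \ref{LemSweep} again, there is a least $k\ge0$ such that $y_k(\alpha_3)$ is singular for some $\alpha_3\in J$. As before, $y_k(\alpha_3)=c(\alpha_3)$. For $j<k$ the function $y_j$ stays, throughout $J$, in a single branch $(s_j^-(\alpha),s_j^+(\alpha))$.

\emph{Step 2. A strip without singular points.} We claim that $G^k_{\alpha_3}$ is defined on the whole segment $S_0=[y_0(\alpha_3),-\psi_0]$. Indeed, each point of $S_0$ other than $-\psi_0$ equals $y_0(\alpha')$ for some $\alpha'\in(\alpha_1,\alpha_3]$. By \eqref{comparison} and induction in $j<k$,
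\begin{equation*}
 s_j^-(\alpha_3)<y_j(\alpha_3)\le G^j_{\alpha_3}(y_0(\alpha'))\le y_j(\alpha')<s_j^+(\alpha')\le s_j^+(\alpha_3).
\end{equation*}
Letting $\alpha'$ tend to $\alpha_1$ and using $s_j^+(\alpha_1)<s_j^+(\alpha_3)$, we obtain the claim for the point $-\psi_0$ too. Write
\begin{equation*}
 S_j=G^j_{\alpha_3}(S_0)=[y_j(\alpha_3),e_j],\qquad 0\le j\le k .
\end{equation*}
For $j\ge1$, $S_j$ is a compact subset of one of the three open image intervals in \eqref{branches}, taken at $\alpha=\alpha_3$.

\emph{Step 3. Closing.} Consider the backward orbit $c_j(\alpha)=G_\alpha^{-j}(c)$. By reversibility, $c_j=\alpha-v_j$, so that $c_j'=f_j\ge1-\eta$. At $\alpha_3$ we have $c_j=y_{k-j}(\alpha_3)$ for $0\le j\le k$. Let $[\alpha_3,\alpha_4)$ be the largest interval on which $c_0,\dots,c_k$ are defined and $c_k<-\psi_0$. Its length is at most $\varepsilon(\alpha_3)/(1-\eta)$, so $\alpha_4\in I_0$.

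On this interval we apply \eqref{comparison} repeatedly, starting from $c_k(\alpha)<e_0=-\psi_0$. This gives $c_j(\alpha)\le e_{k-j}$. Since $c_j$ increases, we obtain
\begin{equation}\label{inside}
 c_j(\alpha)\in S_{k-j},\qquad \alpha_3\le\alpha<\alpha_4,\quad 0\le j\le k .
\end{equation}

Suppose that $c_k$ is not defined at $\alpha_4$. Then there is a least $j<k$ such that $c_j(\alpha_4)$ is an end of its image interval in \eqref{branches}. The ends $\pm\psi_0$ do not move, and $v$ increases with $\alpha$. So, by \eqref{inside}, this end can only be $v$, and it must be the left end. Thus $c_j-v$ is positive on $[\alpha_3,\alpha_4)$ and vanishes at $\alpha_4$, whence $(c_j-v)'(\alpha_4)\le0$. On the other hand, $c_j=v$ means that $v_j=c$, which is possible in $I_0$ only for $j\ge n_0$. Then \eqref{fast} gives $(c_j-v)'=f_j-g'(\alpha_4)>0$, a contradiction.

Therefore $c_k$ is defined at $\alpha_4$, and $c_k(\alpha_4)=-\psi_0$ by maximality. This means that $v_k(\alpha_4)=a$, which was excluded. So attracting cycles exist for a dense set of $\alpha$.

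\emph{Step 4. From cycles to attractors.} An attracting cycle persists when $\alpha$ varies slightly. Denote its points again by $y_j(\alpha)$. If $R_\alpha$ is the return map at $y_j$, then $y_j'=\partial_\alpha R/(1-R_\alpha')<0$.

The corresponding ray is nowhere tangent to the inner wall. It meets the outer wall at a characteristic point only if some $y_j-\alpha$ vanishes modulo $\pi$. It meets a wall on the axis only if some $y_j-\frac\alpha2$, or some $\chi_j+\frac\alpha2$ with $\chi_j=g^{-1}(y_j-\alpha)$, equals $\frac\pi2$ modulo $\pi$. By \eqref{gprime}, all these functions strictly decrease with $\alpha$. So none of these events occurs after an arbitrarily small change of $\alpha$.

An angle modulo $\pi$ corresponds to four pairs consisting of a point and a family. Hence the ray in the annulus is periodic. We fold it into the half-plane $r\ge0$, where its edges become legs, and take its least period. No leg is then repeated in the same direction. Nor is a leg repeated in the opposite direction: otherwise, moving from the two occurrences towards each other, we would find a leg having both directions at once, or two consecutive legs which coincide. So we have a closed ray.

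The neighboring rays can be parametrized by $y$, or by $\cos(y-\alpha)$, which is proportional to the height of the vertex. Since $\sin(y-\alpha)\neq0$, the two parameters are equivalent. Hence a positive power of $\mu$ equals a positive power of $R_\alpha'$, and $\mu<1$.
\end{proof}

The absolutely continuous spectrum is a closed subset of $[-1,1]$. So Theorems \ref{ThAC} and \ref{ThDense} together give our main result.

\begin{theorem}\label{Main}
Let $\Omega=\{\eta<|x|<1\}$, $0<\eta<1$. For every $m\in\Z$ the absolutely continuous spectrum of $P_m$ is the whole interval $[-1,1]$. In particular, the inertial modes are not complete in any of the spaces $\Hc_m$, and the orthogonal complement of their span in $\Hc_m$ has infinite dimension.
\end{theorem}

\section{Other containers and further discussion}
A dilation in $z$ transforms characteristic cones into characteristic cones, with another $\kappa$, and preserves the numbers $\mu$. Therefore Theorems \ref{ThDense} and \ref{Main} remain valid for the shell between two concentric homothetic spheroids whose axis is the axis of rotation.

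An attractor also survives any $C^1$-small deformation of the walls within smooth surfaces of revolution. By Theorem \ref{ThAC}, the inertial modes are thus incomplete in all containers of revolution sufficiently close to a given spherical shell. In particular, a slight flattening of either wall does not restore completeness.

Theorem \ref{Main} shows that an arbitrarily small core creates absolutely continuous spectrum at all frequencies, although the ball has none. Both domains have the same interior symbol and the same essential spectrum. They differ in the boundary symbol \eqref{system}: in the ball every closed ray has $\mu=1$, and the determinant does not distinguish the leading order from the weaker ones.

We have not described the singular spectrum. The shell does have some eigenvalues, those of the toroidal modes, see \cite{RGV}, and by our theorem they are embedded in the absolutely continuous spectrum. We do not know whether there are other nonzero eigenvalues, or whether there is singular continuous spectrum. Nor do we prove that the frequencies in Theorem \ref{ThDense} have full measure, as the computations in \cite{RGV} suggest. A description of the whole spectrum, like the one given in \cite{DWZ} for planar domains, would require control of all rays, including those tangent to the inner wall.

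Finally, the rotational symmetry is essential for our argument. It makes the return map one-dimensional, so that any closed ray with $\mu\ne1$ is an attractor in one of the two directions of time. Without this symmetry a closed ray may be of saddle type. It would be interesting to know whether ellipsoids are the only smooth convex containers with a complete system of inertial modes.

\end{document}
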